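\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\zz{{\mathbb{Z}}}
\def\ff{{\mathbb{F}}}
\def\kk{{\Bbbk}}
\def\OO{{\mathbb{O}}}
\def\XX{{\mathbb{X}}}
\def\cc{{\mathcal{C}}}
\def\hh{{\mathcal{H}}}
\def\AA{{\mathcal{A}}}
\def\JJ{{\mathcal{J}}}
\def\DD{{\mathcal{D}}}
\def\xx{{\mathbf{x}}}
\def\yy{{\mathbf{y}}}
\def\del{{\partial}}
\def\kh{{\widetilde{Kh}}}
\def\bn{{\widetilde{BN}}}
\def\hfk{{\widehat{HFK}}}
\def\Cl{{\operatorname{Cl}}}
\def\To{{\ \rightarrow \ }}

\begin{document}

\title[A skein triangle for the full knot Floer complex]{An unoriented skein exact triangle for the full knot Floer complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the full link Floer complex, with integer coefficients, satisfies an unoriented skein exact triangle once the sums $U_i+V_i$ of the variables on the different components are identified. For knots this is no condition at all. Iterating the triangle gives a spectral sequence from equivariant Khovanov homology to the homology of the full knot Floer complex. In particular, we obtain integral spectral sequences from reduced Khovanov homology to $\hfk$ and from reduced Bar-Natan homology to $HFK^-$, and Rasmussen's rank inequality over every field.
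\end{abstract}

\maketitle

\section{Introduction}

Khovanov homology \cite{K} and knot Floer homology \cite{OS1}, \cite{R1} each come in several versions. On the Khovanov side, the equivariant complex $CKh$ of \cite{K2} is built from the Frobenius algebra
$$ \AA = \zz[h,t][X]/(X^2-hX-t), \qquad \Delta(1) = X\otimes 1 + 1 \otimes X - h. $$
A basepoint makes it a complex of free $\AA$-modules. Setting $X=0$ at the basepoint gives reduced Bar-Natan homology $\bn$ \cite{BN}, and setting $X=h=0$ gives reduced Khovanov homology $\kh$. On the Floer side, a knot has a full complex over $\zz[U,V]$. Setting $V=0$ gives $HFK^-$, and setting $U=V=0$ gives $\hfk$. The two ground rings are isomorphic, via
\begin{equation} \label{dict}
X = V, \qquad h = U+V, \qquad t = -UV.
\end{equation}
We will see that this isomorphism underlies a relation between the two theories.

Khovanov homology has an exact triangle relating a link to its two resolutions at a crossing. Manolescu \cite{M} found such a triangle for $\hfk$ over $\ff=\zz/2\zz$, in which some terms are tensored with an extra two-dimensional vector space. That paper leaves open whether the other versions of knot Floer homology have a triangle. It also asks whether iterating the triangle leads to Khovanov homology, which would explain the rank inequality conjectured by Rasmussen \cite{R2}.

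Wong \cite{W} reproved Manolescu's triangle with grid diagrams and lifted it to $\zz$. Baldwin and Levine \cite{BL} iterated it, and found that the resulting $E_2$ page is not a link invariant. Dowlin \cite{D} used an oriented cube of resolutions instead, and obtained a spectral sequence from $\kh$ to $\hfk$ over $\mathbb{Q}$. The results closest to ours are due to Nahm, who works over $\ff$ with the unoriented theory of \cite{OSS2}, where the two variables on each component are set equal. For that theory Nahm proved a triangle without extra factors in any three-manifold \cite{N1}, and iterated it to get a spectral sequence from Khovanov homology \cite{N2}. Both papers ask for versions over $\zz$ and in grid homology.

Our main result is a triangle over $\zz$ in which $U$ and $V$ stay independent. Let $L \subset S^3$ be an oriented link with $l$ components, and let $CFL(L)$ be its link Floer complex over $\zz[U_1,V_1,\dots,U_l,V_l]$ \cite{OS2}, with the signs of \cite{MOST}. Define
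$$ \cc(L) = CFL(L)/(U_1+V_1 = U_2+V_2 = \dots = U_l+V_l), $$
and write $h$ for the common value of the sums. \emph{For a knot, $\cc$ is the full knot Floer complex.} We grade $\cc(L)$ by $\delta = M - A + (l-1)/2$, where $M$ is the Maslov grading and $A$ is the total Alexander grading. The differential and all the variables have degree $-1$. Given a basepoint $p \in L$, let $U$ and $V$ be the variables of the component containing $p$. For a $\zz[U,V]$-module $B$, set
$$ \hh(L;B) = H_*\bigl(\cc(L)\otimes_{\zz[U,V]} B\bigr). $$

Draw a crossing with the overpass running from north to south. The resolution $L_0$ joins north to west and south to east, and $L_1$ joins north to east and south to west. Thus the oriented resolution is $L_0$ at a negative crossing and $L_1$ at a positive one.

\begin{theorem} \label{main}
Let $L_0$ and $L_1$ be the resolutions of $L \subset S^3$ at a crossing, and let $p$ be a basepoint away from it. Give the three links any orientations that agree at $p$. Then, up to grading shifts, $\cc(L)$ is homotopy equivalent over $\zz[U,V]$ to the cone of a homogeneous chain map $\cc(L_0) \to \cc(L_1)$. Hence, for every $\zz[U,V]$-module $B$, there is an exact triangle
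$$ \hh(L;B) \To \hh(L_0;B) \To \hh(L_1;B) \To \hh(L;B). $$
\end{theorem}

Taking $V=0$ gives a triangle in which each knot contributes its $HFK^-$. Taking $h=0$ and reducing mod $2$ gives a triangle for Nahm's groups. We explain in Section~\ref{sec:main} how to recover the theorem of Manolescu and Wong.

The triangle can be iterated. We write $\overline{L}$ for the mirror of $L$, and $i$ and $q$ for the homological and quantum gradings on $CKh$.

\begin{theorem} \label{cube}
Let $\DD$ be a diagram of an oriented link $L \subset S^3$ with a basepoint. For every $\zz[U,V]$-module $B$, there is a spectral sequence of $\zz[U,V]$-modules converging to $\hh(L;B)$, with
$$ (E_1,d_1) \cong CKh(\overline{\DD}) \otimes_{\AA} B, $$
where $\AA$ is identified with $\zz[U,V]$ by \eqref{dict}. The differential $d_r$ raises $i$ by $r$, and it vanishes for even $r \geq 2$. If $B$ is graded, so is the spectral sequence, with $\delta = (q-1)/2 - i$ on $CKh$.
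\end{theorem}

\begin{corollary} \label{cor}
For a knot $K \subset S^3$, with coefficients in any commutative ring, there are $\delta$-graded spectral sequences
$$ \kh(\overline{K}) \ \Rightarrow \ \hfk(K), \qquad \bn(\overline{K}) \ \Rightarrow \ HFK^-(K). $$
In the second one, $h$ acts as $U$. For a link $L$ with $l$ components and a basepoint, and for any field $\kk$,
$$ \dim \hfk(L;\kk) \leq 2^{l-1} \dim \kh(L;\kk). $$
\end{corollary}

The inequality is Rasmussen's conjecture, in the form given in \cite[Conjecture 1.1]{BLS}. The papers \cite{D} and \cite{N2} prove it in characteristics zero and two, respectively, and match the $\delta$-gradings up to an overall shift. The spectral sequence to $HFK^-$ appears to be new over every coefficient ring. Together with the absolute grading, it lets us compare the invariant $\tau$ with Rasmussen's invariant $s$ \cite{R3}.

\begin{corollary} \label{stau}
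Let $K$ be a knot and $\kk$ a field. Suppose that $\kh^{\,i}(K;\kk)=0$ for all odd $i \leq -3$, as happens if $K$ has a diagram with at most two negative crossings. Then $2\tau(K) \leq s(K)$, where both invariants are taken over $\kk$.
\end{corollary}

The triangle is not special to $S^3$. For a link in a closed, connected, oriented three-manifold $Y$, define $\cc(Y,L)$ in the same way, but over $\ff$, with power series coefficients, and using all $\mathrm{Spin}^c$ structures. Let $\hh(Y,L)$ be its homology.

\begin{theorem} \label{general}
If $L, L_0, L_1 \subset Y$ differ inside a ball as in Theorem~\ref{main}, then there is an exact triangle of $\ff[[U,V]]$-modules
$$ \hh(Y,L) \To \hh(Y,L_0) \To \hh(Y,L_1) \To \hh(Y,L). $$
The same holds after setting $V=0$, or $U=V$, or $U=V=0$ in the complexes.
\end{theorem}

The proofs count no polygons other than those in the Floer differential. We build one complex with a three-step filtration, whose graded pieces are the complexes of the three links, and show that it is acyclic.

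Several ingredients come from earlier work. Complexes with one variable for each basepoint and $\del^2 \neq 0$ are due to Zemke \cite{Z1}. Cancelling $\del^2$ against Koszul matrix factorizations is an idea of Dowlin \cite{D}. Wong \cite{W} placed the three links on one grid, and Nahm \cite{N1} used local systems on attaching curves. The modules in Section~\ref{sec:special} resemble those of \cite{JKS}. An instanton counterpart of Theorem~\ref{cube}, in characteristic two, was proved by Kronheimer and Mrowka \cite{KM}.

Some questions remain. We do not show that the pages after $E_2$ are link invariants, and we do not compare our maps with those of Dowlin or Nahm. We keep track of $\delta$, but not of the Alexander grading. Outside $S^3$ we work only over $\ff$.

\section{Grid complexes with weights} \label{sec:grid}

All our variables commute and have degree $-1$. A \emph{complex} is a $\frac12\zz$-graded module with an endomorphism of degree $-1$ and square zero. We begin with some standard algebra.

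\begin{lemma} \label{alg}
Let $C$ be a complex of free modules over a polynomial ring $\zz[x_1,\dots,x_s]$, with degrees bounded above.
\begin{enumerate}
\item[(a)] If $C$ is acyclic, it is contractible. Hence quasi-isomorphisms between such complexes are homotopy equivalences, and $C \simeq H_*(C)$ whenever $H_*(C)$ is free.
\item[(b)] If $C/(x_1,\dots,x_s)$ is acyclic, so is $C$.
\item[(c)] If $C = C' \oplus C''$ as modules, and the component $C' \to C''$ of the differential is an isomorphism, then $C$ is acyclic.
\item[(d)] If instead that component is $x_j$ times an isomorphism, then the projection $C \to C''/x_jC''$ is a quasi-isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the module of cycles is its own syzygy, up to a shift. The ring has finite global dimension, so this module is projective and $C$ splits. For (b), if $C/x_jC$ is acyclic then $x_j$ is bijective on $H_*(C)$, which is bounded above and therefore zero; now use induction. In (c), $C$ is the direct sum of $C'$ and its isomorphic image under the differential. In (d), the kernel $C' \oplus x_jC''$ is acyclic by (c).
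\end{proof}

For a lattice $E$, let $\zz[E]$ be the polynomial ring generated by the linear forms on $E$. Let $Q$ be a quadratic form on $E$, with bilinear form $\langle e,e'\rangle = Q(e+e')-Q(e)-Q(e')$. A \emph{factorization} of $Q$ is a finitely generated free graded $\zz[E]$-module $C$, with an endomorphism $D$ of degree $-1$ such that $D^2=Q$, and an involution $\varepsilon$ of degree zero anticommuting with $D$. If $Q$ vanishes on a direct summand $F \subset E$, then $C|_F = C \otimes_{\zz[E]} \zz[F]$ is a complex. Write $D$ as a matrix, and let $D_e$ be its derivative in the direction $e \in E$. Then
\begin{equation} \label{homotopy}
D D_e + D_e D = \langle e, \cdot \rangle.
\end{equation}

We call $Q$ \emph{split} if $Q = x_1y_1+\dots+x_my_m$, where the $x_j$ and $y_j$ are part of a coordinate system. Let $R \subset E$ be the radical, where these $2m$ coordinates vanish. A sublattice $P$ is \emph{Lagrangian} if $Q|_P=0$ and $P$ maps isomorphically onto a rank $m$ summand of $E/R$. We write $C_P$ for $C|_{R \oplus P}$, viewed as a complex over $\zz[R]$ through the projection $R \oplus P \to R$. The next lemma is a form of Kn\"orrer periodicity \cite{Kn}.

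\begin{lemma} \label{reduce}
Let $C$ be a factorization of a split form $Q$.
\begin{enumerate}
\item[(a)] The graded homotopy type of $C_P$ over $\zz[R]$ does not depend on $P$.
\item[(b)] Let $F \subset E$ be a summand with $Q|_F=0$, and set $N = F \cap R$. Suppose that the image of $F$ in $E/R$ is a summand of rank $m$. Let $\zz[N]$ act on $C|_F$ through any retraction $F \to N$. Then
$$ C|_F \simeq C_P \otimes_{\zz[R]} \zz[N]. $$
Moreover, every linear form on $F$ that vanishes on $N$ acts null-homotopically on $C|_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\Cl$ be the Clifford algebra of $E$, with relations $e^2=-Q(e)$. Let $T$ be a $\Cl$-module that is finitely generated and free over $\zz$, placed in degree zero. Pull $C$ back to $R \times E$ by the map $(r,e) \mapsto r+e$, and tensor it with $T$. The operator $D(r+e) \otimes 1 + \varepsilon \otimes e$ has square $Q(r+e)-Q(e)=0$. Call the resulting complex $C[T]$.

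Take $T_P = \Cl/(\Cl\cdot P)$. Choose a basis $v_j$ of $P$. Since $E/R$ is unimodular, there are vectors $f_j$ with $\langle v_i,f_j\rangle = \delta_{ij}$. After adding combinations of the $v_i$ to them, we may assume that $Q$ vanishes on their span $P'$. Then $E = R \oplus P \oplus P'$ and $T_P = \Lambda^*(R \oplus P')$, where $R \oplus P'$ acts by exterior multiplication and $P$ by contractions. Apply Lemma~\ref{alg}(d) once for each basis vector of $R \oplus P'$. This gives $C[T_P] \simeq C_P$ over $\zz[R]$.

It now suffices to show that the $\Cl$-module $T_P$ is independent of $P$. The element $\pi = \prod_j(-v_jf_j)$ is idempotent and $\Cl \cdot P = \Cl\cdot(1-\pi)$, so $T_P$ is projective. The ideal $\mathfrak{n} \subset \Cl$ generated by $R$ is nilpotent, and $\Cl/\mathfrak{n}$ is the algebra of integer $2^m \times 2^m$ matrices. The quotient $T_P/\mathfrak{n}T_P$ is free of rank $2^m$ over $\zz$, so it is the standard module. Projective modules that are isomorphic modulo a nilpotent ideal are isomorphic.

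(b) The kernel of the retraction is Lagrangian. If we take it as $P$, the two complexes are equal, so the first claim follows from (a). A linear form on $F/N$ extends to $E/R$, and so has the form $\langle e,\cdot\rangle$. The second claim follows from \eqref{homotopy}.
\end{proof}

We use toroidal grid diagrams as in \cite{MOS}, \cite{MOST}. A grid $G$ of size $n$ has two markings in each row and in each column. Joining them, with vertical segments passing over horizontal ones, gives a link $L$. An orientation of $L$ divides the markings into sets $\OO$ and $\XX$. A \emph{state} is a set of $n$ lattice points, one on each horizontal and each vertical circle. A rectangle from a state $\xx$ to a state $\yy$ has its lower left and upper right corners in $\xx$.

We need the following facts about the signs $\mathcal{S}(r)=\pm1$ of empty rectangles \cite[Sections 2 and 4]{MOST}. If a domain between two different states is a composite of two empty rectangles, it has exactly two such decompositions, and the two products of signs are opposite. The composites from a state to itself are the rows and the columns, each occurring once. The product of signs is $+1$ for a row and $-1$ for a column.

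Give each square a \emph{weight} in a commutative ring. Let $w(r)$ be the product of the weights of the squares in a region $r$, and set
$$ \del \xx = \sum_{\yy} \ \sum_{r \in \mathrm{Rect}^\circ(\xx,\yy)} \mathcal{S}(r)\, w(r)\, \yy. $$
By the facts above,
\begin{equation} \label{curv}
\del^2 = \sum_{\text{rows } r} w(r) - \sum_{\text{columns } c} w(c).
\end{equation}

For now, give each marking its own variable as weight, and all other squares weight $1$. We get a factorization $C(G)$ of a quadratic form $Q_G$ on $\zz^{2n}$, with $\varepsilon(\xx)$ the sign of the permutation $\xx$. The grading is
\begin{equation} \label{delta}
\delta(\xx) = \tfrac12\bigl( \JJ(\xx-\OO,\xx-\OO) + \JJ(\xx-\XX,\xx-\XX) + n+1 \bigr).
\end{equation}
Here $\JJ$ is the symmetrization of the bilinear form that counts pairs of points with the first strictly southwest of the second. By the formulas for $M$ and $A$ in \cite[Section 1]{MOST}, this equals $M-A+(l-1)/2$. For an empty rectangle $r$ from $\xx$ to $\yy$, the difference $\delta(\xx)-\delta(\yy)$ is $1$ minus the number of markings in $r$. Thus the orientation affects $C(G)$ only through a grading shift.

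List the weights along one component as $o_1,x_1,\dots,o_s,x_s$, where $o_j$ and $x_j$ belong to the $O$ and the $X$ in one row. This component contributes $\sum_{j=2}^s (o_j-o_1)(x_j-x_{j-1})$ to $Q_G$. So $Q_G$ is split, with $m=n-l$. Its radical consists of the weights that equal a constant $U_i$ on the $O$'s and a constant $V_i$ on the $X$'s of the $i$th component.

A Lagrangian $P_0$ is cut out by the vanishing of all the $X$-weights and of one $O$-weight on each component. By definition, $CFL(L)=C(G)_{P_0}$. This is the direct sum of all the filtration levels of the Alexander-filtered complex $C^-(G)$ of \cite{MOST}, with the $V_i$ acting as inclusions. The filtered quasi-isomorphism type of $C^-(G)$ over $\zz[U_1,\dots,U_l]$ is a link invariant \cite[Theorem 1.2]{MOST}. Hence so is the graded homotopy type of $CFL(L)$. Modulo $2$, it is the complex defined by holomorphic disks \cite{MOS}.

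\begin{lemma} \label{unlink}
For an oriented unlink $L$ with $l$ components,
$$ H_*(\cc(L)) \cong \zz[h,V_1,\dots,V_l]/(V_1^2-hV_1 = \dots = V_l^2-hV_l) = \AA^{\otimes l}, $$
where the tensor product is over $\zz[h,t]$. The element $1$ has degree $(l-1)/2$.
\end{lemma}

\begin{proof}
Use the grid made of $l$ squares of size $2 \times 2$ along the diagonal, with the $O$'s on the diagonal. The $i$th Alexander grading of a state is $-1$ if it contains the center of the $i$th square, and $0$ otherwise. The complex in which all weights are zero is obtained from $\widehat{CFL} = CFL/(U_i,V_i)$ by killing the remaining $l$ variables. These act null-homotopically, by \eqref{homotopy}. So its homology is a sum of copies of $H_*(\widehat{CFL})$, shifted by all the vectors in $\{0,-1\}^l$. It follows that $H_*(\widehat{CFL})$ lies in Alexander multi-degree zero.

Let $C_0 \subset CFL(L)$ be the summand of Alexander multi-degree zero, a free module over the polynomial ring in the elements $W_i=U_iV_i$. No state has a positive Alexander grading, so setting all $V_i=1$ identifies $C_0$ with the unfiltered complex $C^-(G)$. That complex does not depend on the $X$'s, which can be moved to form an unknot. By invariance and a computation in the $2\times2$ grid, $H_*(C_0)=\zz[W]$, generated in Maslov degree zero. Each $W_i$ acts as $W$, by \eqref{homotopy}.

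Consider the multiplication map
$$ C_0 \otimes_{\zz[W_1,\dots,W_l]} \zz[U_1,V_1,\dots,U_l,V_l] \To CFL(L). $$
Modulo all the $U_i$ and $V_i$, it projects a filtered complex with associated graded $\widehat{CFL}$ onto its top graded piece. This is a quasi-isomorphism, because the other pieces are acyclic. By Lemma~\ref{alg}, the map itself is a homotopy equivalence. Finally, $\zz[h,V_1,\dots,V_l]$ is free over the polynomial ring in the elements $W_i=V_i(h-V_i)$, so we can compute the homology of $\cc(L)$ by extending scalars in $H_*(C_0)$.
\end{proof}

\section{Special grid diagrams} \label{sec:special}

A \emph{block} in a grid consists of two adjacent columns and four consecutive rows, containing all four markings of those columns in one of the following patterns. We name the markings by their weights.
$$
\begin{array}{|c|c|} \hline \phantom{w_0} & w_2 \\ \hline & w_1 \\ \hline z & \\ \hline w_0 & \\ \hline \end{array}
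\qquad\qquad
\begin{array}{|c|c|} \hline & w_2 \\ \hline w_1 & \\ \hline z & \\ \hline & w_0 \\ \hline \end{array}
\qquad\qquad
\begin{array}{|c|c|} \hline w_2 & \\ \hline & w_1 \\ \hline z & \\ \hline & w_0 \\ \hline \end{array}
$$
These are patterns $0$, $1$ and $2$; in pattern $i$ the left column contains $z$ and $w_i$. We require the four horizontal segments of the link to leave the block to the left. Pattern $2$ then contains a single crossing. Its north, west, south and east ends lead to the four rows, from top to bottom. So patterns $0$ and $1$ are its resolutions $L_0$ and $L_1$.

Take a diagram of $L$ and choose $k$ of its crossings. By a planar isotopy, we can put each chosen crossing in pattern $2$ inside a very small box, and make the rest of the diagram rectilinear and generic, with vertical overpasses. This gives a grid with $k$ blocks, no two of which share a row or a column. We call it a \emph{special grid diagram}. For $I \in \{0,1,2\}^k$, let $G_I$ be the grid with pattern $I_v$ in block $v$, and $L_I$ its link. We may assume that the basepoint $p$ lies on a horizontal segment. We always orient $L_I$ so as to agree with $L$ at $p$.

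Let $E = \zz^{2n+k}$, with coordinates the weights of the markings and one more variable $u$ for each block. We describe the construction at one block and omit the index $v$. Let $e_1,e_2,e_3$ be the elementary symmetric functions of $w_0,w_1,w_2$, and set
$$ A = \zz[E][\xi]/\bigl((\xi-w_0)(\xi-w_1)(\xi-w_2)\bigr). $$
The element $\xi$ is not a zero divisor, and $e_3/\xi = \xi^2-e_1\xi+e_2$. Put $\mu_1=w_0$ and $\mu_2=w_0w_1$. For $j=1,2$, the ideal $J_j=(\xi,\mu_j) \subset A$ is free over $\zz[E]$, with basis $\mu_j,\xi,\xi^2$.

Give the squares of the block the weights
$$
\begin{array}{|c|c|} \hline \xi & w_2/\xi \\ \hline 1 & w_1 \\ \hline z & 1 \\ \hline 1 & w_0 \\ \hline \end{array}
$$
in $A[\xi^{-1}]$. Let $\beta$ be the vertical circle through the middle of the block. To its five lattice points in the block, from bottom to top, we attach the ideals
$$ A,\ J_1,\ J_1,\ J_2,\ A. $$
To its other lattice points we attach $A$. In each row, multiplication by the weight to the right of $\beta$ carries the lower ideal into the upper one. Multiplication by the weight to the left carries the upper ideal into the lower one. We call these the \emph{upward} and \emph{downward} maps.

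For a state $\xx$, let $M_v(\xx)$ be the ideal attached to the point of $\xx$ on the circle $\beta_v$, and let $M(\xx) = \bigotimes_v M_v(\xx)$, the tensor product being over $\zz[E]$. Then $\del$ preserves $\bigoplus_\xx M(\xx)\,\xx$. Indeed, a rectangle with its left side on $\beta$ moves the point on $\beta$ up, and acts by a composite of upward maps. One with its right side on $\beta$ acts by downward maps. Any other rectangle fixes that point, and covers both squares or neither in each row of the block.

The two columns of the block contribute $-(z\xi+\xi^2-e_1\xi+e_2)$ to \eqref{curv}. To remove $\xi$ from this expression, set
$$ a = \xi+z-u, \qquad b = \xi-e_1+u, \qquad \Omega = e_2+ze_1-u(e_1+z)+u^2. $$
The identity on which everything rests is
\begin{equation} \label{key}
ab = (z\xi+\xi^2-e_1\xi+e_2) - \Omega.
\end{equation}
Let $\Lambda$ be the exterior algebra on generators $\theta_1,\dots,\theta_k$, placed in degree zero. Write $\theta_v$ also for exterior multiplication, and $\theta_v^*$ for the dual contraction. Define
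$$ C = \bigoplus_\xx M(\xx)\,\xx \otimes \Lambda, \qquad D = \del + \varepsilon \sum_v (a_v\theta_v + b_v\theta_v^*). $$
By \eqref{curv} and \eqref{key}, $D^2$ is multiplication by the quadratic form
$$ Q = \sum_{\text{rows } r} w(r) \ - \sum_{\text{columns } c \text{ not in a block}} w(c) \ - \ \sum_v \Omega_v $$
on $E$. We grade $C$ by adding the polynomial degree in $M(\xx)$ to the degree $\delta(\xx)$ in $G_{(2,\dots,2)}$, up to an overall shift. Then $D$ has degree $-1$, and it anticommutes with the product of $\varepsilon$ and the parity on $\Lambda$.

Next we filter $C$. At each block put $g_0=1$, $g_1=\xi-w_0$, $g_2=(\xi-w_0)(\xi-w_1)$ and $g_3=0$. For $M$ equal to $A$, $J_1$ or $J_2$, let $M^i = M \cap g_iA$. These submodules are preserved by $\xi$ and by the upward and downward maps. The following bases are adapted to the filtration:
\begin{equation} \label{bases}
A: \ g_0,\ g_1,\ g_2; \qquad J_1: \ w_0g_0,\ g_1,\ g_2; \qquad J_2: \ w_0g_0+g_1,\ w_1g_1,\ g_2.
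\end{equation}
Suppose that for each $v$ we choose a nonempty set $T_v \subset \{0,1,2\}$ of consecutive integers. Replacing $M_v$ by $M_v^{\min T_v}/M_v^{\max T_v+1}$ gives a subquotient $C_T$ of $C$, which is again a factorization of $Q$. When each $T_v = \{I_v\}$ is a single element, we write $C_I$.

\begin{lemma} \label{pieces}
Up to a grading shift, $C_I$ is $C(G_I) \otimes \Lambda$ with the operator $\del+\varepsilon\sum(a_v\theta_v+b_v\theta_v^*)$, where now
$$ a_v = (\text{sum of the left column}) - u_v, \qquad b_v = u_v - (\text{sum of the right column}), $$
the sums being those of the weights of the markings in block $v$ of $G_I$.
\end{lemma}

\begin{proof}
On $M^i/M^{i+1}$, the element $\xi$ acts as $w_i$. This gives the formulas for $a$ and $b$. In the bases \eqref{bases}, the downward map on this quotient is $w_i$ in the row of $w_i$, it is $z$ in the row of $z$, and it is $1$ in the other two rows. In each row, the product of the upward and downward maps is the weight of the marking. So these maps are exactly the weights of the squares in pattern $i$.
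\end{proof}

\section{Proof of Theorem~\ref{main}} \label{sec:main}

To get complexes, we restrict to a sublattice on which $Q$ vanishes. For a row $r$, let $\sigma_r$ be the sum of the weights of its two markings. Define $\sigma_c$ in the same way for a column $c$ that is not in a block. For the left and right columns of a block, let $\sigma_c$ be $u$ and $e_1+z-u$, respectively. Expanding the squares, we find
$$ \sum_r \sigma_r = \sum_c \sigma_c, \qquad 2Q = \sum_r \sigma_r^2 - \sum_c \sigma_c^2. $$
Order the components of $L$ cyclically. Choose a bijection $\pi$ from rows to columns that sends some row of each component to a column of the next. Set
$$ F = \{ \sigma_r = \sigma_{\pi(r)} \text{ for all rows } r \} \subset E. $$
This is a summand of rank at least $n+k+1$, on which $Q$ vanishes. We regard $\zz[F]$ as an algebra over $\zz[U,V]$, by letting $U$ and $V$ be the weights of the $O$ and the $X$ in the row through $p$.

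\begin{lemma} \label{identify}
For every $I \in \{0,1,2\}^k$ and every orientation of $L_I$, the complex $C_I|_F$ is homotopy equivalent over $\zz[U,V]$ to $\cc(L_I)$, with all degrees raised by a constant $\gamma(I)$. On homology, each $\sigma_r$ acts as $h$, and the weight of each $X$ on the $i$th component acts as $V_i$.
\end{lemma}

The constant $\gamma(I)$ may depend on the orientation.

\begin{proof}
Let $l$ be the number of components of $L_I$. Let $E'=\zz^{2n+2k}$, with coordinates the weights and independent variables $a_v,b_v$. The formulas of Lemma~\ref{pieces} embed $E$ as a summand of $E'$. They also show that $C_I$ is the restriction of a factorization $C'$ of the form $Q_{G_I}+\sum a_vb_v$ on $E'$. This form is split, with $m=n-l+k$, and its radical $R$ is that of $Q_{G_I}$. Let $P$ be the Lagrangian spanned by $P_0$ and the $a_v$ directions. By Lemma~\ref{alg}(d), $C'_P \simeq CFL(L_I)$.

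Let $N \subset R$ be the summand of rank $l+1$ on which all the sums $U_i+V_i$ agree. We claim that $F \cap R=N$, and that the same holds modulo every prime. A point of $N$ lies in $F$, with all $u_v=h$. Conversely, at a point of $F \cap R$ we have $a_v=b_v=0$. So every $\sigma_c$ is the actual sum of its column in $G_I$, and the two columns of a block have the same sum.

Form a graph whose vertices are the rows, the blocks, and the columns not in a block. Give it one edge for each marking, joining its row to its column or block, and one edge for each pair $(r,\pi(r))$. This graph is independent of $I$, and it is connected by the choice of $\pi$. At a point of $F \cap R$, the sums at the two ends of every edge agree. So all the sums agree, which proves the claim.

It follows that $F/N \to E'/R$ is injective modulo every prime, so its image is a summand. The rank of the image is at least $(n+k+1)-(l+1)=m$. It is at most $m$, because the form vanishes on it.

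Thus Lemma~\ref{reduce}(b) applies. Choose one $X$ on each component, including the one in the row through $p$. Their weights and $U+V$ restrict to coordinates on $N$, and so define a retraction $F \to N$. With this retraction we get $C_I|_F \simeq CFL(L_I)\otimes_{\zz[R]}\zz[N] = \cc(L_I)$. The last assertion holds because linear forms vanishing on $N$ act as zero on homology.
\end{proof}

\begin{lemma} \label{acyclic}
If $T_v=\{0,1,2\}$ for some $v$, then $C_T|_F$ is acyclic.
\end{lemma}

\begin{proof}
Using the filtrations, we may assume that every other $T_{v'}$ is a single element. By Lemma~\ref{alg}(b), we may set all the coordinates of $E$ to zero. By Lemma~\ref{pieces}, the other blocks then behave as ordinary parts of a grid, and their $a_{v'}$ and $b_{v'}$ vanish. So we may assume that there is only one block, and that
$$ D = \del + \varepsilon\,\xi\,(\theta+\theta^*). $$
Note that $\theta+\theta^*$ is invertible.

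Call all the markings other than $w_0,w_1,w_2$ \emph{fixed}. A rectangle containing a fixed marking contributes zero. There is a fixed marking in every row, and in every column except the right column $c_0$ of the block.

A nonnegative domain from a state to itself is a combination of rows and columns. We can normalize it so that the smallest row coefficient is zero, and then all the coefficients are nonnegative. If it avoids the fixed markings, it is therefore a multiple of $c_0$.

Write $\xx \succeq \yy$ if a sequence of rectangles avoiding the fixed markings leads from $\xx$ to $\yy$. By the previous paragraph, any such rectangle between two equivalent states lies in $c_0$. So the equivalence classes are the pairs $\{\xx,\xx'\}$ joined by two rectangles that together fill $c_0$. Ordering the classes compatibly with $\succeq$ filters the complex. It suffices to show that the piece belonging to each pair is acyclic. In that piece, the two rectangles act by composites of upward maps.

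Modulo the variables, $A$ has basis $1,\xi,\xi^2$, with $\xi^3=0$, and $J_j$ has basis $\mu_j,\xi,\xi^2$. On $J_j$, multiplication by $\xi$ sends $\xi$ to $\xi^2$ and kills the other two basis vectors. The upward maps in the rows of $w_0$, $w_1$, $w_2$ are
$$ A \to J_1,\ \ 1 \mapsto \mu_1; \qquad J_1 \to J_2,\ \ \mu_1 \mapsto \mu_2; \qquad J_2 \to A,\ \ \mu_2 \mapsto \xi^2, $$
and each of them kills the other two basis vectors. The remaining upward maps are identities.

If one of the two rectangles misses these three rows, it acts by an isomorphism, and we are done by Lemma~\ref{alg}(c). Otherwise, $\xx$ and $\xx'$ carry two different modules among $A,J_1,J_2$. In each $J_j$ that occurs, the span of $\xi$ and $\xi^2$, tensored with $\Lambda$, is a direct summand of the piece. It is acyclic by Lemma~\ref{alg}(c), and we discard it.

If the two modules are $J_1$ and $J_2$, what remains is the isomorphism $\mu_1 \otimes \Lambda \to \mu_2 \otimes \Lambda$. If they are $A$ and $J_j$, what remains has a subcomplex $\mu_j \otimes \Lambda \to \xi^2 \otimes \Lambda$, with quotient $1 \otimes \Lambda \to \xi \otimes \Lambda$. Both arrows are isomorphisms. In each case the piece is acyclic.
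\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take a special grid diagram with one block, at the given crossing. There is a short exact sequence of free complexes
$$ 0 \To C_{2}|_F \To C_{\{0,1,2\}}|_F \To C_{\{0,1\}}|_F \To 0. $$
The middle one is contractible, by Lemmas~\ref{acyclic} and \ref{alg}(a). So $C_{\{0,1\}}|_F$ is homotopy equivalent to $C_2|_F$, with degrees raised by one. On the other hand, $C_{\{0,1\}}|_F$ is the cone of a map $C_0|_F \to C_1|_F$. Lemma~\ref{identify} identifies the three terms. Homotopy equivalences and cones are preserved by tensoring with $B$.
\end{proof}

To recover the triangle of \cite{M} and \cite{W}, consider the one link among the three that has the most components. Choose a marking on each of its components, and set their weights and $U+V$ equal to zero in the sequence above. That link now contributes $\hfk$. For each of the other two links, two of the chosen markings lie on one component. By Lemma~\ref{reduce}(b), the last weight to be killed acts null-homotopically, so these links contribute $\hfk \otimes \zz^2$.

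\section{The cube of resolutions} \label{sec:cube}

We first compute the shifts in Lemma~\ref{identify}. A similar computation appears in \cite{OSS2}.

\begin{lemma} \label{shift}
Suppose that $I$ and $I'$ differ only at $v$, and that the same sets $\OO$ and $\XX$ orient both $L_I$ and $L_{I'}$. Then $\gamma(I')-\gamma(I)$ is $-1/2$ if $(I_v,I'_v)$ is $(0,1)$ or $(1,2)$, and it is $-3/2$ if $(I_v,I'_v)=(0,2)$.
\end{lemma}

\begin{proof}
Take a state $\xx$ whose point on the middle circle of each block is at the bottom of that block. There the generator of $M^i/M^{i+1}$ is $g_i$, which has degree $-i$. When the pattern changes, the only part of \eqref{delta} that changes is $\frac12(\JJ(\OO,\OO)+\JJ(\XX,\XX))$. It changes through the pairs of markings in the block that have the same type, with one southwest of the other.

There are two such pairs in pattern $0$, and one in pattern $1$. In pattern $2$ the only candidate is the pair $z,w_1$. These have the same type if the labels also orient pattern $0$, and different types if they also orient pattern $1$. So in all three cases $\delta(\xx)$ drops by $1/2$, and $\gamma(I')-\gamma(I) = -(I'_v-I_v)+1/2$.
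\end{proof}

\begin{proof}[Proof of Theorem~\ref{cube}]
Take a special grid diagram for $\DD$ with a block at every crossing. Let $\mathcal{X}=C_T|_F$, where $T_v=\{0,1\}$ for all $v$. Apply the argument for Theorem~\ref{main} at one block after another. This shows that $\mathcal{X}$ is homotopy equivalent to $C_{(2,\dots,2)}|_F$ with degrees raised by $k$, and hence to a shift of $\cc(L)$. Filter $\mathcal{X}$ by $|I|=\sum I_v$. Then
$$ E_1 = \bigoplus_{I \in \{0,1\}^k} H_I, \qquad H_I = H_*(C_I|_F). $$

\emph{The vertices.} Color the regions of $\DD$ as a checkerboard, and orient each complete resolution as the boundary of the black regions. Choose the coloring so that this agrees with $L$ at $p$. All the complete resolutions are then oriented by the same sets $\OO$ and $\XX$. Let $l_I$ be the number of circles in $L_I$. By Lemmas~\ref{unlink} and \ref{identify}, $H_I \cong \AA^{\otimes l_I}$. This is a cyclic $\zz[F]$-module, on which $U+V$ acts as $h$ and the weight of each $X$-marking acts as $X$ on its circle.

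\emph{The grading.} Normalize the grading of $C$ so that $\gamma(0,\dots,0)=0$. By Lemma~\ref{shift}, $\gamma(I)=-|I|/2$ for the checkerboard orientation. Lemma~\ref{unlink} holds for every orientation, so the same is true for every orientation of the unlink $L_I$.

Let $n_\pm$ be the numbers of positive and negative crossings of $\DD$. The oriented resolution has $|I|=n_+$. Starting from it and applying Lemma~\ref{shift} at each crossing, we get $\gamma(2,\dots,2)=-n_+-3n_-/2$. Therefore $\mathcal{X}$ is $\cc(L)$ with degrees lowered by $n_-/2$. In the grading of $\cc(L)$, the element $1 \in H_I$ has degree
\begin{equation} \label{vertex}
(l_I-1-|I|+n_-)/2.
\end{equation}
Our $0$- and $1$-resolutions are Khovanov's for the diagram $\overline{\DD}$. In $CKh(\overline{\DD})$, the element $1$ at the vertex $I$ has $i=|I|-n_+$ and $q=l_I+|I|+n_--2n_+$. So \eqref{vertex} equals $(q-1)/2-i$.

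\emph{The edges.} The differential $d_1$ is a sum of $\zz[F]$-linear maps $f: H_I \to H_{I'}$ of degree $-1$, one for each edge of the cube. Each is determined by $f(1)$. If two circles merge, then $f(1)$ is an integer $c$ by \eqref{vertex}, so $f$ is $c$ times the multiplication.

If a circle splits, then $f(1)$ is a linear form in $h$ and the $V_j$. Say that the new circles have variables $V_1$ and $V_2$. The corresponding weights agree on $H_I$, so in the polynomial ring
$$ (V_1-V_2)f(1) = \sum_j c_j(V_j^2-hV_j), \qquad \sum_j c_j=0, $$
for some integers $c_j$. Setting $V_1=V_2$ gives $c_j=0$ for $j>2$. Hence $f(1)=c(V_1+V_2-h)$ with $c=c_1$, and $f$ is $c$ times the comultiplication.

As in \cite{N1}, we use the exact triangle to show that $c=\pm1$. By Lemmas~\ref{identify} and \ref{acyclic}, $f$ fits into an exact triangle with the homology $H$ of a link that has a one-crossing diagram. That link is an unlink with $\min(l_I,l_{I'})$ components, so $H$ is free over $\zz[U,V]$, and its rank is the smaller of the ranks of $H_I$ and $H_{I'}$. If $c=0$, the rank of $H$ would be their sum. If $|c|>1$, the cokernel of $f$, which embeds in $H$, would have $c$-torsion. So $c=\pm1$.

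Around each square face of the cube, the two composites of Khovanov's unsigned maps are equal. They are also nonzero, since comultiplication is injective and multiplication kills neither $1$ nor $V_1+V_2-h$. As $d_1^2=0$, the four signs $c$ around each face have product $-1$. Any two such systems of signs differ by changes of sign at the vertices. Hence $(E_1,d_1) \cong CKh(\overline{\DD})$.

\emph{Parity and coefficients.} The parity involution of $C$ anticommutes with $D$. It acts on $H_I$ by a sign, because $H_I$ is generated over $\zz[F]$ by its top degree part, which is $\zz$. The edge maps are nonzero, so this sign is $(-1)^{|I|}$ up to a global choice. Thus $d_r=0$ for even $r \geq 2$.

Finally, $H_I$ is free over $\zz[U,V]$. So $C_I|_F \simeq H_I$ by Lemma~\ref{alg}(a), compatibly with parity. The filtered complex $\mathcal{X} \otimes_{\zz[U,V]} B$ therefore has $E_1 = CKh(\overline{\DD}) \otimes_\AA B$, and it has all the stated properties.
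\end{proof}

\section{An example}

Let $K$ be the right-handed trefoil. Its full complex has three generators $x_0,x_1,x_2$, all in degree $\delta=-1$, and
$$ \del x_1 = Ux_0+Vx_2 = (U-V)x_0+V(x_0+x_2). $$
The complex $CKh(\overline{K})$ reduces to three copies of $\AA$, in homological degrees $-3$, $-2$ and $0$. Its differential is multiplication by $h-2X=U-V$ from degree $-3$ to degree $-2$. This accounts for the first term in the last expression.

When $V=0$ the second term disappears, and $\bn(\overline{K}) \cong \zz[U] \oplus \zz \cong HFK^-(K)$. When $U=V$ it is the first term that disappears. Then $E_2=\zz[V]^3$, while the limit is $\zz[V] \oplus \zz$. This forces a differential $d_3$ from degree $-3$ to degree $0$, equal to multiplication by $\pm V$. Modulo $2$, these are the groups found in \cite{N2}.

\section{Ranks and concordance invariants}

\begin{proof}[Proof of Corollary~\ref{cor}]
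Let $\kk$ be a commutative ring. The two spectral sequences are the cases $B=\kk$, with $U=V=0$, and $B=\kk[U]$, with $V=0$, of Theorem~\ref{cube}.

Now let $\kk$ be a field and $L$ a link. The first case gives
$$ \dim \hh(L;\kk) \leq \dim \kh(\overline{L};\kk) = \dim \kh(L;\kk). $$
The complex computing $\hh(L;\kk)$ is free over the polynomial ring in the $l-1$ variables $V_i$ of the components not containing $p$. Setting these to zero gives the complex computing $\hfk(L;\kk)$. By the long exact sequence, killing one variable at most doubles the dimension of the homology.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{stau}]
We use two standard descriptions of the invariants. The $\kk[h]$-module $\bn(\overline{K})$ has rank one, and modulo torsion it is generated by a class $g$ with $i=0$ and $\delta=-s(K)/2$; see \cite[Section 3]{KWZ}. The largest degree $\delta$ of a non-torsion homogeneous element of $HFK^-(K)$ is $-\tau(K)$; see \cite{OSS}.

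By duality, $\kh^{\,r}(\overline{K})=0$ for odd $r \geq 3$. The quotient $\bn^{\,r}(\overline{K})/h$ embeds in this group, so $\bn^{\,r}(\overline{K})=0$ as well. Only odd differentials occur, so $g$ is a permanent cycle. After inverting $h$, the $E_2$ page has rank one and all later differentials vanish. Hence $g$ is not torsion in $E_\infty$, and it lifts to a non-torsion element of $HFK^-(K)$ of degree $-s(K)/2$. This gives $-s(K)/2 \leq -\tau(K)$.
\end{proof}

\section{Other three-manifolds} \label{sec:general}

We prove Theorem~\ref{general} by replacing the grid with a multi-pointed Heegaard diagram $(\Sigma,\boldsymbol{\alpha},\boldsymbol{\beta})$. The components of $\Sigma-\boldsymbol{\alpha}$ and of $\Sigma-\boldsymbol{\beta}$ play the roles of rows and columns. Each contains two basepoints. We count holomorphic disks of Maslov index one modulo $2$, weighted by their multiplicities at the basepoints.

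We need two known facts. The first is the following statement about a class of index two from $\xx$ to $\yy$. Its number of decompositions into two holomorphic disks of index one is odd exactly when $\xx=\yy$ and the class is a row or a column. This holds whenever there are at least two rows; see \cite[Theorem 5.5]{OS2} and \cite[Lemma 2.1]{Z1}. It gives \eqref{curv} for arbitrary weights.

The second fact is that the restriction $C_{P_0}$ computes the usual link Floer complex. This follows from invariance under Heegaard moves \cite{Z2} and the quasi-stabilization formula \cite[Proposition 5.3]{Z1}. By that formula, adding a pair of basepoints changes $C_{P_0}$ into the cone of the difference of two $O$-weights, one of them new. As usual, weak admissibility is enough when the coefficients are power series.

\begin{proof}[Proof of Theorem~\ref{general}]
\emph{The diagram.} Put $L$ in bridge position, in such a way that the ball around the crossing is a boundary connected summand of the $\beta$-handlebody. Add bridges so that no $\alpha$-arc joins two of the four ends of the crossing. We can then model the crossing on a block whose right column has been capped off to a disk $c_0$, bounded by one of the $\beta$-circles. We take $c_0$ small, so that the $\alpha$-circles meet it in disjoint chords.

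The points $w_0,w_1,w_2$ lie next to $\beta=\del c_0$, and $z$ lies in the column on the other side. As before, the three patterns give diagrams for $L_0$, $L_1$ and $L$. Call the basepoints other than $w_0,w_1,w_2$ fixed. Every row, and every column except $c_0$, contains a fixed basepoint.

From each $\beta$-circle other than $\beta$, push one finger to each side, through the adjacent column, until its tip is next to a fixed basepoint. Consider a nonnegative domain from a generator to itself that avoids the fixed basepoints. If one of these circles occurred in its boundary, the multiplicities in the two fingertips would have opposite signs. So the domain is a combination of rows and $c_0$, and therefore a multiple of $c_0$. In particular, the three diagrams are weakly admissible.

\emph{The complex.} Use the weights $w_0,w_1,w_2/\xi$ just inside $c_0$, and the weight $\xi$ just outside it, opposite $w_2/\xi$. Attach $A$, $J_1$ and $J_2$ to the three arcs into which these places divide $\beta$, as in Section~\ref{sec:special}.

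The boundary of a nonnegative domain runs along $\beta$ in a path, which we may take to be monotone. Its weight is the composite of the upward or downward maps along this path, times a monomial in the weights of the basepoints. The exponent of $w_i$ in this monomial is the smaller of the two multiplicities across $\beta$ at $w_i$. So the weight maps $M(\xx)$ into $M(\yy)$.

The sum defining $\del$ converges. Indeed, among infinitely many nonnegative domains from $\xx$ to $\yy$ with the same multiplicities at the fixed basepoints, two would differ by a nonnegative domain. That difference would be a nonzero multiple of $c_0$, which has index two, so they could not both have index one. We can now define $D$, the filtration and $F$ as before, and Lemma~\ref{pieces} is unchanged.

\emph{The algebra.} Over a power series ring, Lemma~\ref{alg}(b) follows from Nakayama's lemma, since our complexes are finitely generated. Parts (c) and (d) are unchanged. The proofs of Lemmas~\ref{reduce} and \ref{identify} then give chains of quasi-isomorphisms in place of homotopy equivalences. By the five lemma, these remain quasi-isomorphisms when we kill linearly independent linear forms in the variables. This covers both the passage from $R$ to $N$ and the specializations in the theorem.

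\emph{Acyclicity.} In the proof of Lemma~\ref{acyclic}, define $\succeq$ using nonnegative domains that avoid the fixed basepoints. Any such domain between equivalent generators is supported in $c_0$. So the classes are again pairs: the two generators agree away from $\beta$, and occupy the two ends of one chord. The only such domains of index one are the two bigons into which that chord cuts $c_0$. Each has a unique holomorphic representative up to translation, and acts by a composite of upward maps. The pieces of the filtration are thus the ones already shown to be acyclic. The triangle now follows from the short exact sequence in the proof of Theorem~\ref{main}.
\end{proof}

\end{document}
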